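\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corox}[thmx]{Corollary}

\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Vol}{Vol}
\numberwithin{equation}{section}

\begin{document}

\title{K\"ahler threefolds with no extremal metric for any complex structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that infinitely many $2$-sphere bundles over $\CP^2$ are rational projective threefolds but carry no extremal K\"ahler metric, whatever complex structure and K\"ahler class are chosen. We also construct, in every dimension $n\geq 3$, smooth projective toric varieties with no extremal metric in any K\"ahler class. Neither phenomenon occurs for complex surfaces.
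\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Calabi \cite{Ca1} proposed to look for a canonical metric in a K\"ahler class on a compact complex manifold among the critical points of
$$\mathrm{Cal}(\omega)=\int_X S(\omega)^2\,\omega^n,$$
where $S(\omega)$ is the scalar curvature. These are the extremal metrics. They include the constant scalar curvature K\"ahler (cscK) metrics, and hence the K\"ahler--Einstein metrics.

For a fixed K\"ahler class, existence is governed by stability. This was established for K\"ahler--Einstein metrics on Fano manifolds by Chen--Donaldson--Sun \cite{CDS} and Tian \cite{Ti}. For cscK metrics in rational classes, Trusiani \cite{Tr} proved that existence is equivalent to uniform K-stability modulo automorphisms, building among others on the estimates of Chen--Cheng \cite{CC}. Unstable classes are common. Moreover, Levine \cite{Le} and Burns--de Bartolomeis \cite{BdB} found complex surfaces on which no K\"ahler class contains an extremal metric.

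One therefore asks how much freedom is needed to restore existence. The most effective tool has been to blow up or to resolve singularities. Arezzo--Pacard \cite{AP} and Arezzo--Pacard--Singer \cite{APS} treated points, and Seyyedali--Sz\'ekelyhidi \cite{SS} treated submanifolds. Najafpour \cite{Na} treated weighted blow-ups of orbifold singularities of depth one, and Boucksom--Jonsson--Trusiani \cite{BJT} treated resolutions of Fano type. Sj\"ostr\"om Dyrefelt \cite{SD} recently proved that every projective variety is birational to a cscK manifold. All of these results change the underlying manifold. In complex dimension two such a change is never necessary, and in the toric case it is enough to change the K\"ahler class.

\begin{thmx}[\cite{Sh}, \cite{WZ}]\label{A}
Every compact K\"ahler surface is deformation equivalent to a surface with an extremal metric. Every smooth projective toric surface has an extremal metric in some K\"ahler class.
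\end{thmx}

In this paper we show that both statements fail in dimension three. For an integer $d\equiv 0,1 \pmod 4$, let $M_d$ be the $2$-sphere bundle over $\CP^2$ obtained by projectivizing a complex vector bundle of rank two with $c_1^2-4c_2=d$. It is a closed simply connected $6$-manifold with $b_2=2$ and $b_3=0$.

\begin{thmx}[Theorem \ref{mainB}]\label{B}
Let $d\geq 0$. Then $M_d$ is diffeomorphic to a smooth rational projective threefold. It carries an extremal K\"ahler metric, for some complex structure and some K\"ahler class, if and only if $d$ is a perfect square. If $d$ is not a square, then no simply connected compact complex threefold with the integral cohomology ring of $M_d$ has an extremal K\"ahler metric.
\end{thmx}

The smallest example is $M_5$. For these manifolds the failure of Calabi's problem is a property of the homotopy type.

\begin{corox}\label{C}
There are infinitely many smooth rational projective threefolds, no two of them homotopy equivalent, none of which is deformation equivalent, or even homotopy equivalent, to a manifold with an extremal K\"ahler metric.
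\end{corox}

Our second result concerns toric manifolds. Donaldson \cite{Do} found toric surfaces with unstable K\"ahler classes, and Hwang--Sato--Yotsutani \cite{HSY} found toric Fano manifolds with no extremal metric in the first Chern class. On the positive side, besides Theorem \ref{A}, every Bott manifold has extremal metrics in some classes \cite{BCT}.

\begin{thmx}[Theorem \ref{mainD}]\label{D}
For every $n\geq 3$ there is a smooth projective toric variety of dimension $n$ that has no extremal metric in any K\"ahler class.
\end{thmx}

In dimension three the examples are resolutions of an explicit toric orbifold with eight rays. We know of no earlier examples as in Theorem \ref{B} or Theorem \ref{D}. We prove Theorem \ref{B} only in dimension three, and we make no claim for $d<0$.

Our strategy for Theorem \ref{B} has two steps. First, the cubic form and Mori theory show that every K\"ahler structure on $M_d$ is a projective bundle $\bP(E)$ with $E$ unstable and not split. This way of using the cubic form goes back to Campana--Peternell \cite{CP} and Okonek--Van de Ven \cite{OV}. Second, we degenerate $\bP(E)$ along the destabilizing subsheaf, following Ross--Thomas \cite{RT}. For each $d$ there are infinitely many types of bundles $E$, and some of them are invariant under a torus, so that an extremal metric need not be cscK. The main point is an inequality, valid for all these bundles and all K\"ahler classes at once, which shows that the torus can never compensate for the instability.

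For Theorem \ref{D} we start from fans over a triangulated cube. Such fans were used by Fulton \cite{Fu}, and related ones by Fujino--Payne \cite{FP}, to produce non-projective toric varieties with few line bundles or few nef line bundles. We perturb a non-projective fan so that it barely becomes projective. Then all the moment polytopes of all its resolutions are close to one octahedron, and we choose the lattice so that this octahedron is unstable.

The paper is organized as follows. In \S\ref{s2} we determine the K\"ahler structures on $M_d$. In \S\ref{s3} we construct the toric orbifold and describe the moment polytopes of its resolutions. In \S\ref{s4} we state the known obstructions to extremal metrics that we use. In \S\ref{s5} we prove the inequality for projective bundles. Finally, in \S\ref{s6} we destabilize the octahedron and prove the main theorems.

\section{Ruled threefolds over the projective plane}\label{s2}

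Let $E$ be a holomorphic vector bundle of rank two on $\CP^2$, and let $\varphi:\bP(E)\to\CP^2$ be the bundle of its one-dimensional quotients. The number $d(E)=c_1^2-4c_2$ does not change when $E$ is twisted by a line bundle. Topological bundles on $\CP^2$ are classified by their Chern classes, so $\bP(E)$ is diffeomorphic to $M_{d(E)}$.

\begin{lemma}\label{bundles}
Let $d>0$ with $d\equiv0,1\pmod 4$. There is a holomorphic bundle with $d(E)=d$. After a twist, every such bundle fits into an exact sequence
\begin{equation}\label{seq}
0\to\cO\to E\to I_Z(-k)\to0,\qquad k>0,\qquad d=k^2-4|Z|,
\end{equation}
where $Z$ is a finite subscheme of length $|Z|$. If $d$ is not a square, then $Z\neq\emptyset$ and $k\geq3$.
\end{lemma}

\begin{proof}
Choose $k>0$ with $k\equiv d\pmod 2$ and $k^2\geq d$, and a set $Z$ of $(k^2-d)/4$ points. Since $H^2(\cO(k))=0$, Serre's construction gives a locally free extension \eqref{seq}. Conversely, semistable bundles satisfy $d(E)\leq0$ by Schwarzenberger's inequality, so a line subsheaf of maximal degree gives \eqref{seq}. See \cite{OSS} for both facts. If $d$ is not a square, then $|Z|\geq1$ and $d\geq5$, so $k^2\geq9$.
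\end{proof}

Let $H_0$ be the hyperplane class and let $\xi=\frac12c_1(T_{\bP(E)/\CP^2})$. Then $\xi^2=\frac d4H_0^2$ and
\begin{equation}\label{cubic}
(a\xi+bH_0)^3=a\left(\tfrac d4a^2+3b^2\right).
\end{equation}
For two classes $A,B\in H^2$ of a threefold, set
$$D(A,B)=\big(A^3\cdot B^3-A^2B\cdot AB^2\big)^2-4\big(A^3\cdot AB^2-(A^2B)^2\big)\big(A^2B\cdot B^3-(AB^2)^2\big).$$
This is the discriminant of a binary cubic form. A change of basis multiplies it by the sixth power of the determinant, and it does not depend on the orientation. For $\bP(E)$ and the integral basis $H_0,\ c_1(\cO(1))$, it equals $d(E)$. Thus $d$ is determined by the cohomology ring of $M_d$.

\begin{proposition}\label{classification}
Let $d>0$ be a non-square. Let $X$ be a simply connected compact K\"ahler threefold whose integral cohomology ring is isomorphic to that of $M_d$. Then $X\cong\bP(E)$ for a holomorphic bundle $E$ on $\CP^2$ with $d(E)=d$.
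\end{proposition}

\begin{proof}
Since $b_2=2$ and $b_1=b_3=0$, we have $h^{2,0}=0$ and $\chi(\cO_X)=1$. In particular $X$ is projective, of Picard rank two. By Miyaoka \cite{Mi}, a smooth projective threefold with nef canonical bundle has $\chi(\cO)\leq0$. Hence $K_X$ is not nef, and there is an extremal contraction $\psi:X\to Y$ with $Y$ of Picard rank one. Let $A$ be the pull-back of an ample class. By Mori's classification \cite{Mo} there are four cases.

\emph{Case 1: $Y$ is a curve.} Then $A^3=A^2B=0$ for all $B$. So $d=0$, which is false.

\emph{Case 2: $\psi$ contracts a divisor $B$ to a point.} Then $A^2B=AB^2=0$, so $D(A,B)=(A^3\cdot B^3)^2$. So $d$ is a square, which is false.

\emph{Case 3: $\psi$ is the blow-up of a smooth curve $\Gamma$ in a smooth threefold $Y$.} Since $b_3(X)=0$, the curve $\Gamma$ is rational and $b_3(Y)=0$. Since $\chi(\cO_Y)=1$, Miyaoka's theorem shows that $Y$ is Fano. Let $A$ be the ample generator, $V=A^3$, $-K_Y=iA$ and $\delta=A\cdot\Gamma$. By the classification of Fano threefolds \cite{IP},
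$$(V,i)\in\{(1,4),\ (2,3),\ (5,2),\ (22,1)\}.$$
The exceptional divisor $B$ satisfies $A^2B=0$, $AB^2=-\delta$ and $B^3=2-i\delta$, and $A,B$ is an integral basis. Hence
$$d=V^2(i\delta-2)^2-4V\delta^3.$$
This is positive only for $(V,\delta)=(1,2)$ and $(V,\delta)=(22,1)$. In the first case $d=4$ is a square. In the second case the cubic form is $22x^3-3xy^2+y^3$, which has no nontrivial rational zero, whereas $H_0^3=0$. So this case does not occur either.

\emph{Case 4: $\psi$ is a conic bundle over a smooth surface.} The surface $Y$ is simply connected with $b_2=1$, so $Y\cong\CP^2$ by Yau's theorem \cite{Ya}. Let $A$ be the class of a line. Then $A^3=0$, so \eqref{cubic} shows that $A$ corresponds to $mH_0$ for some integer $m$. The class of a fiber is $A^2=m^2H_0^2$, and it has anticanonical degree $2$. Hence $m=\pm1$, and some integral class has degree one on the fibers. In an extremal conic bundle, a singular fiber is numerically twice a curve. So there are no singular fibers. The Brauer group of $\CP^2$ is trivial, so $X=\bP(E)$, and $d(E)=d$ by the invariance of $D$.
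\end{proof}

\section{A toric orbifold and its resolutions}\label{s3}

We work in Euclidean space $\bR^3$ and use outer normals for polytopes. For positive integers $\nu$ and $\mu$, set
$$e_0=\tfrac1\nu(1,1,1),\quad e_1=(1,-1,-1),\quad e_2=(-1,1,-1),\quad e_3=(-1,-1,1),\quad r=-\mu e_0+e_1-e_3.$$
Let $N$ be the lattice generated by $e_0,e_1,e_2$. Since $e_1+e_2+e_3=-\nu e_0$, the vector $e_0$ and any two of $e_1,e_2,e_3$ form a basis of $N$.

The seven vectors $e_0,\pm e_1,\pm e_2,\pm e_3$ point to seven vertices of the cube $[-1,1]^3$. The vector $r$ is a positive multiple of
$$r'=(-1+t,\,-1,\,-1-t),\qquad t=2\nu/\mu,$$
which is close to the eighth vertex when $\mu\gg\nu$. On each face of the cube we choose a diagonal, as follows.
$$\begin{array}{l|c|c}
\text{face}&\text{chosen diagonal}&\text{other two vertices}\\ \hline
x_1=1&e_0,\ e_1&-e_2,\ -e_3\\
x_1=-1&e_2,\ e_3&-e_1,\ r\\
x_2=1&e_0,\ e_2&-e_1,\ -e_3\\
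x_2=-1&e_1,\ e_3&-e_2,\ r\\
x_3=1&-e_1,\ -e_2&e_0,\ e_3\\
x_3=-1&-e_3,\ r&e_1,\ e_2
\end{array}$$
Each row gives two cones, spanned by the chosen diagonal and one of the other two vertices.

\begin{lemma}\label{fan}
For $\mu\gg\nu$, these twelve cones form a complete simplicial projective fan. The six cones spanned by the chosen diagonals are smooth, and so are all the cones containing $e_0$.
\end{lemma}

\begin{proof}
Take the convex hull of $r'$ and the seven vertices of the cube other than $(-1,-1,-1)$. For small $t$, its faces are the quadrilaterals in the planes $x_1=1$, $x_2=\pm1$ and $x_3=1$, together with four triangles. The triangles come from splitting the faces $x_1=-1$ and $x_3=-1$ along the chosen diagonals. The fan over the faces of this polytope is projective. Perform the star subdivisions at the rays $e_1$, $e_2$ and $-e_1$, in this order. They insert the other four chosen diagonals and preserve projectivity \cite[\S11.1]{CLS}.

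Each of the five maximal cones containing $e_0$ is spanned by $e_0,\pm e_i,\pm e_j$ with $1\leq i<j\leq3$, so it is smooth. Each chosen diagonal that does not contain $e_0$ forms a basis of $N$ together with $e_0$.
\end{proof}

Let $X_{\nu,\mu}$ be the projective toric orbifold defined by this fan.

\begin{definition}
An \emph{admissible resolution} of $X_{\nu,\mu}$ is a smooth projective toric variety whose fan refines the fan of $X_{\nu,\mu}$ and contains all of its smooth cones.
\end{definition}

Admissible resolutions exist by \cite[Theorem 11.1.9]{CLS}. Each K\"ahler class on one of them has a moment polytope, defined up to translation, whose normal fan is the fan of the resolution. Let
$$O=\{|x_1|+|x_2|+|x_3|\leq1\},\qquad F=O\cap\{x_1+x_2+x_3=1\}$$
be the regular octahedron and its facet with normal $e_0$.

\begin{proposition}\label{rigid}
Fix $\nu$ and let $\mu_j\to\infty$. Let $P_j$ be the moment polytope of any K\"ahler class on any admissible resolution of $X_{\nu,\mu_j}$. After passing to a subsequence, rescaling and translating, $P_j$ converges to $O$ in the Hausdorff distance, and the facet $F_j$ of $P_j$ with normal $e_0$ converges to $F$.
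\end{proposition}

\begin{proof}
Normalize $P_j$ to contain the origin and to have diameter $2$. A subsequence converges to a compact convex set of diameter $2$. The support functions $\chi_j$ converge locally uniformly to its support function $\chi$. Each $\chi_j$ is linear on the cones over the chosen diagonals. Hence $\chi$ is convex, and it is linear on the cones over the six chosen diagonals of the unperturbed cube.

Consider a face of the cube, with chosen diagonal $u,u'$ and other vertices $w,w'$. Since $u+u'=w+w'$,
\begin{equation}\label{face}
\chi(u)+\chi(u')=\chi(u+u')\leq\chi(w)+\chi(w').
\end{equation}
Let $\chi_\pm$ be the sum of the values of $\chi$ at the four vertices with $x_1x_2x_3=\pm1$. Summing \eqref{face} over the first four rows of the table gives $2\chi_+\leq2\chi_-$. Summing over the last two rows gives $\chi_-\leq\chi_+$. So \eqref{face} is an equality on every face.

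It follows that on each face $\chi$ agrees with a linear function at the four vertices and at the center. By convexity, $\chi$ is linear on the cone over that face. The six equalities also say that the restriction of $\chi$ to the eight vertices is affine, say $\chi(u)=\langle m,u\rangle+c$. Therefore $\chi(u)=\langle m,u\rangle+c\max_i|u_i|$ on all of $\bR^3$. The limit is thus $m+cO$, and $c=1$ because the diameter is $2$.

By Lemma \ref{fan}, the cones containing $e_0$ are not subdivided. Hence $F_j$ is defined by $\langle x,e_0\rangle=\chi_j(e_0)$ and the five inequalities
$$\langle x,u\rangle\leq\chi_j(u),\qquad u\in\{e_1,e_2,-e_1,-e_2,-e_3\}.$$
The limiting conditions define the triangle $F$, which has nonempty interior in its plane. So $F_j\to F$.
\end{proof}

\section{Extremal K\"ahler metrics}\label{s4}

We use three known results.

\begin{theorem}[LeBrun--Simanca \cite{LS}]\label{open}
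On a compact K\"ahler manifold, the K\"ahler classes that contain an extremal metric form an open set.
\end{theorem}

Let $L$ be an ample $\mathbb Q$-line bundle on a smooth threefold $X$, and put $R_m=H^0(X,mL)$ for $m$ sufficiently divisible. Let $T$ be a maximal torus of $\Aut(X,L)$ modulo scalars, and let $\mathfrak t$ be the real vector space spanned by its one-parameter subgroups. A $T$-invariant finitely generated filtration $\mathcal F^\bullet$ of $\bigoplus R_m$ defines a $T$-equivariant test configuration. Its generator $\eta$ acts on $\mathcal F^jR_m/\mathcal F^{j+1}R_m$ as multiplication by $j$. The elements of $\mathfrak t$ act on the same graded spaces through their weights. For $A,B\in\mathfrak t\oplus\bR\eta$, write
$$\dim R_m=a_0m^3+a_1m^2+\cdots,\qquad \tr A=b_0m^4+b_1m^3+\cdots,$$
and define
$$\cL(A)=12\left(b_1-\frac{a_1b_0}{a_0}\right),\qquad
\langle A,B\rangle=6\lim_{m\to\infty}m^{-5}\left(\tr AB-\frac{\tr A\,\tr B}{\dim R_m}\right).$$
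The Donaldson--Futaki invariant is a positive multiple of $-\cL(\eta)$. The \emph{extremal element} $h\in\mathfrak t$ is defined by $\cL(A)=\langle A,h\rangle$ for all $A\in\mathfrak t$. Relative K-semistability takes the following form.

\begin{theorem}[Stoppa--Sz\'ekelyhidi \cite{StS}]\label{relative}
If $c_1(L)$ contains an extremal metric, then $\cL(\eta)\leq\langle\eta,h\rangle$ for every $T$-equivariant test configuration.
\end{theorem}

Now let $P$ be the moment polytope of a K\"ahler class on a smooth toric variety. On a facet with primitive normal $u$, put $d\sigma=dA/|u|$, where $dA$ is the Euclidean measure. Let $\Pi_P$ be the $L^2(P)$-orthogonal projection onto affine functions, and set
$$\cL_P(f)=\int_{\partial P}(f-\Pi_Pf)\,d\sigma .$$
Equivalently, $\cL_P(f)=\int_{\partial P}f\,d\sigma-\int_PfA\,dx$, where $A$ is the affine function for which this expression vanishes on affine functions. By Calabi \cite{Ca2}, an extremal metric is torus invariant after applying an automorphism. Integrating its equation by parts gives the following.

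\begin{theorem}[Donaldson \cite{Do}, Zhou--Zhu \cite{ZZ}]\label{toric}
If the class contains an extremal metric, then $\cL_P(f)\geq0$ for every continuous convex function $f$ on $P$.
\end{theorem}

\section{Equivariant analysis}\label{s5}

Throughout this section $E$ is a bundle as in \eqref{seq}, the number $d>0$ is not a square, $X=\bP(E)$, and $L$ is an ample $\mathbb Q$-line bundle of degree one on the fibers.

The section of $E$ in \eqref{seq} is unique up to scale. It defines a prime divisor $\Sigma\in|\cO(1)|$, which contains the fibers over $Z$ and maps isomorphically onto $\CP^2\setminus Z$ elsewhere. The torus $T$ acts trivially on cohomology. So it acts on $\CP^2$ and preserves $\Sigma$ and $Z$. We identify $E$ equivariantly with $\varphi_*\cO(\Sigma)$.

\subsection{Equivariant classes}
We work in $T$-equivariant cohomology, evaluated at the extremal element $h$. To simplify the formulas we put
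$$H=\tfrac k2H_0,\qquad z=\frac{4|Z|}{k^2}\in(0,1),\qquad w=1-z,\qquad \gamma=\frac6k\leq2,$$
and we divide all integrals by $k^2/4$. This divides $\cL$ and $\langle\ ,\ \rangle$ by the same constant, so Theorem \ref{relative} is unaffected.

Choose the equivariant lift of $H$ whose values $\lambda_1,\lambda_2,\lambda_3$ at the three coordinate points of $\CP^2$ have sum zero. Put $\rho^2=\frac12\sum\lambda_i^2$ with $\rho\geq0$. Then $\prod(H-\lambda_i)=0$, so
$$\int_{\CP^2}H^2=1,\qquad\int_{\CP^2}H^3=0,\qquad\int_{\CP^2}H^4=\rho^2,\qquad c_1(\CP^2)=\gamma H.$$
Define $\kappa\in\bR$ by $c_1(E)=-2(H+\kappa)$. Since $c_2(E)=[Z]$, the class $\xi=\frac12c_1(T_{X/\CP^2})$ satisfies
$$\Sigma=\xi-H-\kappa,\qquad c_1(X)=2\xi+\gamma H,\qquad \xi^2=(H+\kappa)^2-[Z].$$

The points of $Z$ are fixed by $T$. Let $\bar\lambda$ and $\overline{\lambda^2}$ be the averages of the values of $H$ and $H^2$ over $Z$, counted with multiplicity. Pairing with $1,H,H^2$ gives $[Z]=z(H^2+\bar\lambda H+\overline{\lambda^2}-\rho^2)$. Therefore
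\begin{equation}\label{pq}
\xi^2=wH^2+pH+q,\qquad p=2\kappa-z\bar\lambda,\qquad q=\kappa^2+z(\rho^2-\overline{\lambda^2}).
\end{equation}
The push-forward $\varphi_*$ sends $\xi^{2j+1}$ to $(wH^2+pH+q)^j$, and it kills even powers of $\xi$.

Finally, write $c_1(L)=\alpha=\xi+bH$. We shift the weights on $L$ by a constant so that this holds equivariantly, which does not change $\cL$ or $\langle\ ,\ \rangle$. Put
$$v=\alpha^3=w+3b^2,\qquad s=\frac{3c_1(X)\alpha^2}{v}=\frac{6(w+b^2+\gamma b)}{v}.$$

The next lemma is where we use that $E$ does not split. It bounds the vertical part $\kappa$ of $h$ by the part that moves the base.

\begin{lemma}\label{constraints}
We have $b>1+\sqrt z$ and $|p|\leq4b\rho$.
\end{lemma}

\begin{proof}
Since $\alpha$ is ample, the numbers $\alpha\cdot\Sigma\cdot H=b-1$ and $\alpha^2\cdot\Sigma=(b-1)^2-z$ are positive. This gives the first claim.

Let $x\in Z$, and let $\lambda\in\{\lambda_1,\lambda_2,\lambda_3\}$ be the value of $H$ at $x$. For large $m$, the restriction $R_m\to H^0(\varphi^{-1}(x),mL)$ is surjective. The weights of $h$ on the target have mean $mb\lambda$, because $\xi$ takes opposite values at the two poles of the fiber. The fiber lies in $\Sigma$, so these weights also occur in the image of $R_m$ in $H^0(\Sigma,mL)$.

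On $\Sigma\setminus\varphi^{-1}(Z)\cong\CP^2\setminus Z$ we have $\cO(1)=\det E$, and hence $\alpha=(b-1)H-\kappa$. Sections of a line bundle on $\CP^2\setminus Z$ extend across $Z$. So the weights in question, divided by $m$, lie in the interval $(b-1)[\lambda_{\min},\lambda_{\max}]-\kappa$. Thus $b\lambda$ lies in this interval, which means that
$$\kappa=(b-1)(\lambda'-\lambda)-\lambda\quad\text{for some }\lambda'\in[\lambda_{\min},\lambda_{\max}].$$
Since $\sum\lambda_i=0$, we have
\begin{equation}\label{lambdas}
\lambda_i^2\leq\tfrac43\rho^2,\qquad|\lambda_i|\leq\tfrac76\rho,\qquad\lambda_{\max}-\lambda_{\min}\leq2\rho.
\end{equation}
Hence $|p|\leq2|\kappa|+|\bar\lambda|\leq4(b-1)\rho+\frac72\rho\leq4b\rho$.
\end{proof}

\subsection{The test configuration}
Filter $R_m$ by the order of vanishing along $\Sigma$, so that $\mathcal F^jR_m=H^0(X,mL-j\Sigma)$. This space is zero for $j>m$. The filtration is $T$-invariant. It is finitely generated, because $L$ is ample and $L-\Sigma$ is the pull-back of an ample class on $\CP^2$. Let $\eta$ be its generator, and put
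$$Q=(6-s)b+\gamma,\qquad C=\tfrac12b^4+b^2w+\tfrac1{10}w^2,\qquad W=b^2+\tfrac15w,\qquad U=\tfrac12b^2+\tfrac12b+\tfrac3{20}+\tfrac1{20}w.$$

\begin{lemma}\label{formulas}
We have $0<Q<\cL(\eta)$ and $\cL(h)=Qp$. Moreover,
\begin{align*}
\langle h,h\rangle&=C\rho^2+Wq+\Big(\frac1{10}-\frac{b^2}{v}\Big)p^2,\\
\langle\eta,h\rangle&=\Big(\frac1{20}-\frac b4-\frac{b^2}{v}-\frac{bz}{4v}\Big)p+U\kappa.
\end{align*}
\end{lemma}

\begin{proof}
For large $m$ and $0\leq j\leq m$, the class $mL-j\Sigma-K_X$ is ample. So $mL-j\Sigma$ has no higher cohomology, and all traces are given by the equivariant Riemann--Roch theorem. For $h$ this gives
$$\cL(h)=c_1(X)\alpha^3-\frac s4\alpha^4,\qquad\langle h,h\rangle=\frac{\alpha^5}{10}-\frac1v\Big(\frac{\alpha^4}{4}\Big)^2.$$
For $\eta$ we use $\tr(\eta A)=\sum_{j=1}^m\tr(A|_{\mathcal F^jR_m})$, with $A=1$ and $A=h$, and the Euler--Maclaurin formula. With $\alpha_y=\alpha-y\Sigma$ we obtain
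\begin{align*}
\cL(\eta)&=-\int_0^1\big(3\alpha_y^2(K_X+\Sigma)+s\,\alpha_y^3\big)\,dy,\\
\langle\eta,h\rangle&=\int_0^1\frac{\alpha_y^4}{4}\,dy-\frac{\alpha^4}{4v}\int_0^1\alpha_y^3\,dy.
\end{align*}

We evaluate these with \eqref{pq}. First,
$$\alpha^4=4bp,\qquad c_1(X)\alpha^3=(6b+\gamma)p,\qquad\alpha^5=10C\rho^2+10Wq+p^2,$$
which gives $\cL(h)$ and $\langle h,h\rangle$. Next, with $t=1-y$ we have $\alpha_y=t\xi+(b+y)H+y\kappa$, and so
\begin{align*}
\alpha_y^3&=t^3w+3t(b+y)^2,\\
\alpha_y^2(K_X+\Sigma)&=-t^2w-(b+y)^2-2(\gamma+1)t(b+y),\\
\tfrac14\alpha_y^4&=t^3\big((b+y)p+yw\kappa\big)+3ty(b+y)^2\kappa.
\end{align*}
The integrals of these three expressions over $[0,1]$ are, respectively,
$$\frac v2+b+\frac z4,\qquad-\frac w3-b^2-b-\frac13-(\gamma+1)\Big(b+\frac13\Big),\qquad\Big(\frac b4+\frac1{20}\Big)p+U\kappa.$$
This gives the formula for $\langle\eta,h\rangle$. Using $sv=6(w+b^2+\gamma b)$, it also gives
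$$\cL(\eta)=Q+\frac{(8-s)z}{4}.$$
Finally, $vQ=12b^3-3\gamma b^2+\gamma w$ and $v(8-s)=2w+18b^2-6\gamma b$. Both are positive, because $b>1$ and $\gamma\leq2$.
\end{proof}

\subsection{The main inequality}

\begin{lemma}\label{inequality}
We have $\langle h,h\rangle\geq p\,\langle\eta,h\rangle$.
\end{lemma}

\begin{proof}
Let $\Phi=\langle h,h\rangle-p\langle\eta,h\rangle$. By Lemma \ref{formulas},
$$\Phi=C\rho^2+Wq+\Big(\frac1{20}+\frac b4+\frac{bz}{4v}\Big)p^2-Up\kappa.$$
Substituting $\kappa=\frac12(p+z\bar\lambda)$ and $q=\kappa^2+z(\rho^2-\overline{\lambda^2})$, we find
\begin{equation}\label{Phi}
\Phi=C\rho^2+Wz\Big(\rho^2-\overline{\lambda^2}+\frac{z\bar\lambda^2}{4}\Big)+\Big(\frac{b(b-1)}4-\frac{3z}{40}\Big)zp\bar\lambda+\Big(\frac b{4v}-\frac1{40}\Big)zp^2.
\end{equation}
We bound the four terms of \eqref{Phi} from below, using \eqref{lambdas} and Lemma \ref{constraints}.
\begin{enumerate}
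\item The first term is at least $b^2\rho^2\big(\frac12b^2+1-z\big)$.
\item Since $W\leq\frac65b^2$ and $\overline{\lambda^2}\leq\frac43\rho^2$, the second term is at least $-\frac25zb^2\rho^2$.
\item Since $z<(b-1)^2$, the bracket in the third term lies between $0$ and $\frac14b(b-1)$. Also $|p\bar\lambda|\leq4b\cdot\frac76\rho^2$. So the third term is at least $-\frac76(b-1)zb^2\rho^2$.
\item Since $p^2\leq16b^2\rho^2$, the fourth term is at least $-\frac25zb^2\rho^2$.
\end{enumerate}
With $x=b-1$, it follows that $\Phi\geq b^2\rho^2G$, where
$$G=\tfrac12(1+x)^2+1-z\big(\tfrac95+\tfrac76x\big).$$
If $x\geq1$, then $z<1$ gives $G\geq\frac12x^2-\frac16x-\frac3{10}\geq\frac1{30}$. If $0<x\leq1$, then $z<x^2$ gives
$$G\geq\tfrac32+x-\tfrac{37}{15}x^2\geq\tfrac32-\tfrac{22}{15}x>0.$$
Hence $\Phi\geq0$.
\end{proof}

\begin{proposition}\label{noextremal}
Let $E$ be a holomorphic bundle of rank two on $\CP^2$ such that $d(E)$ is positive and not a square. Then $\bP(E)$ has no extremal metric in any K\"ahler class.
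\end{proposition}

\begin{proof}
Suppose that it has one. Since $h^{2,0}=0$, Theorem \ref{open} lets us assume that the class is rational. We rescale it to have degree one on the fibers. By Lemma \ref{formulas} and Theorem \ref{relative},
$$0<Q<\cL(\eta)\leq\langle\eta,h\rangle.$$
In particular $\langle h,h\rangle>0$. By the definition of $h$ we have $\langle h,h\rangle=\cL(h)=Qp$, so $p>0$. Therefore $\langle h,h\rangle=Qp<p\langle\eta,h\rangle$. This contradicts Lemma \ref{inequality}.
\end{proof}

\section{Convex analysis and the main theorems}\label{s6}

We return to the notation of \S\ref{s3}. When $\nu$ is large, the vectors $\pm e_0$ are much shorter than all other primitive vectors of $N$, so their facets carry almost all of the measure $d\sigma$. Proposition \ref{rigid} controls the facet with normal $e_0$. The facet with normal $-e_0$ is not controlled, and the next lemma allows for the worst case.

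\begin{lemma}\label{test}
There is a convex function $f$ on $\bR^3$ such that $g=f-\Pi_Of$ satisfies
$$\int_Fg\,dA+\int_{-F}\max(g,0)\,dA<0.$$
\end{lemma}

\begin{proof}
For small $\delta>0$, take
$$f=\max\big(0,\ x_2+x_3-1-(1+\delta)x_1\big).$$
This function vanishes on $O\cap\{x_1\geq0\}$, and in particular on $F$. On $-F$ it equals $\max(0,-2-(2+\delta)x_1)$, so its integral over $-F$ is $O(\delta^3)$.

On the slice $x_1=-\beta$ of $O$, with $0<\beta<1$, put $\tau=1-\beta-x_2-x_3\geq0$. Then $f=\max(0,\delta\beta-\tau)$. As long as $\delta\beta\leq2(1-\beta)$, the integral of $f$ over the slice is $\frac12\delta^2\beta^2(1-\beta)$. Let $m$ be the mean of $f$ on $O$, and let $c$ be the barycenter of the measure $f\,dx$ on $O$. As $\delta\to0$, the ratio $m/\delta^2$ has a positive limit. The density $\beta^2(1-\beta)$ on $[0,1]$ has mean $\frac35$. The function $f$ is symmetric in $x_2,x_3$, and its support concentrates on $\tau=0$. Hence
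$$c\to\big(-\tfrac35,\tfrac15,\tfrac15\big).$$

The coordinate functions are orthogonal on $O$, with mean $0$ and mean square $\frac1{10}$. So
$$\Pi_Of(x)=m\,(1+10\langle c,x\rangle).$$
The barycenter of $F$ is $(\frac13,\frac13,\frac13)$, so the mean of $g$ on $F$ is $-m(\frac13+o(1))$. At a point of $-F$ with $x_1=-\beta$ we have $1+10\langle c,x\rangle=8\beta-1+o(1)$, and $\beta$ has density $2(1-\beta)\leq2$ on $-F$. So the mean of $\max(g,0)$ on $-F$ is at most
$$O(\delta^3)+m\Big(2\int_0^{1/8}(1-8\beta)\,d\beta+o(1)\Big)=m\big(\tfrac18+o(1)\big).$$
The two facets have the same area and $\frac18<\frac13$. So any sufficiently small $\delta$ works.
\end{proof}

\begin{proposition}\label{unstable}
Let $\nu$ be sufficiently large, and let $\mu$ be sufficiently large in terms of $\nu$. Then for every K\"ahler class on every admissible resolution of $X_{\nu,\mu}$, the moment polytope $P$ has a continuous convex function $f$ with $\cL_P(f)<0$.
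\end{proposition}

\begin{proof}
Fix $f$ and $g$ as in Lemma \ref{test}, and let $-\theta<0$ be the quantity estimated there. These do not depend on $\nu$. Choose $\nu$ so large that
\begin{equation}\label{nu}
\frac{\nu\,\theta}{\sqrt3}>\operatorname{Area}(\partial O)\,\sup_O|g|.
\end{equation}
Suppose that the conclusion fails for this $\nu$ and a sequence $\mu_j\to\infty$. Then there are moment polytopes $P_j$ such that $\cL_{P_j}\geq0$ on all convex functions. This property is preserved by rescaling and translation. By Proposition \ref{rigid}, we may assume that $P_j\to O$ and $F_j\to F$. Then $g_j=f-\Pi_{P_j}f$ converges to $g$ locally uniformly, and the area of $\partial P_j$ converges to that of $\partial O$.

We split $\cL_{P_j}(f)=\int_{\partial P_j}g_j\,d\sigma$ into three parts.
\begin{enumerate}
\item On $F_j$ we have $d\sigma=\frac\nu{\sqrt3}dA$, and $\int_{F_j}g_j\,dA\to\int_Fg\,dA$.
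\item The facet with normal $-e_0$, if there is one, also has $d\sigma=\frac\nu{\sqrt3}dA$. For large $j$ it lies in any given neighborhood of $-F$. So the upper limit of the integral of $g_j\,dA$ over it is at most $\int_{-F}\max(g,0)\,dA$.
\item The orthogonal projection of $N$ along $e_0$ is a hexagonal lattice whose shortest nonzero vectors have length $\sqrt{8/3}$. So every primitive vector other than $\pm e_0$ has length greater than one, and $d\sigma\leq dA$ on all the other facets.
\end{enumerate}
Adding these, and using \eqref{nu}, we get
$$\limsup_{j\to\infty}\cL_{P_j}(f)\leq-\frac{\nu\,\theta}{\sqrt3}+\operatorname{Area}(\partial O)\,\sup_O|g|<0.$$
This is a contradiction.
\end{proof}

We can now prove the main theorems.

\begin{theorem}\label{mainD}
Let $\nu$ and $\mu$ be as in Proposition \ref{unstable}, and let $\widehat X$ be an admissible resolution of $X_{\nu,\mu}$. For every $n\geq3$, the smooth projective toric variety $\widehat X\times\CP^{n-3}$ has no extremal metric in any K\"ahler class.
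\end{theorem}

\begin{proof}
For $n=3$ this follows from Proposition \ref{unstable} and Theorem \ref{toric}. For $n>3$, the moment polytope of a K\"ahler class is a product $P\times\Delta$, where $P$ is a moment polytope of $\widehat X$ and $\Delta$ is a simplex. If $f$ is pulled back from $P$, then $\Pi_{P\times\Delta}f=\Pi_Pf$. Since $\int_P(f-\Pi_Pf)\,dx=0$, we get $\cL_{P\times\Delta}(f)=\Vol(\Delta)\,\cL_P(f)$. This is negative for the function given by Proposition \ref{unstable}, and Theorem \ref{toric} applies again.
\end{proof}

\begin{theorem}\label{mainB}
Let $d\geq0$ with $d\equiv0,1\pmod4$. Then $M_d$ is diffeomorphic to a smooth rational projective threefold. If $d$ is a square, then $M_d$ carries an extremal K\"ahler metric. If $d$ is not a square, then no simply connected compact complex threefold with the integral cohomology ring of $M_d$ has an extremal K\"ahler metric.
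\end{theorem}

\begin{proof}
If $d=k^2$, then $M_d$ is diffeomorphic to $\bP(\cO\oplus\cO(k))$. This threefold carries Calabi's extremal metrics \cite{Ca1}, or a product metric when $k=0$.

Let $d$ be a non-square. By Lemma \ref{bundles}, $M_d$ is diffeomorphic to a projective bundle over $\CP^2$, which is rational and projective. Let $X$ be a simply connected compact K\"ahler threefold with the cohomology ring of $M_d$. By Proposition \ref{classification}, $X\cong\bP(E)$ with $d(E)=d$. By Proposition \ref{noextremal}, $X$ has no extremal metric.
\end{proof}

The integer $d$ is determined by the cohomology ring, and deformation equivalent manifolds are diffeomorphic. Letting $d$ run through the non-squares $5,8,12,13,\ldots$ in Theorem \ref{mainB} gives Corollary \ref{C}.

\end{document}
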